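\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Compressible Navier--Stokes equations without symmetry]{Global Regular Solutions of the Two-Dimensional\\ Compressible Navier--Stokes Equations\\ with Critical Density-Dependent Viscosities\\ and Large Initial Data without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

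\begin{abstract}
We study planar barotropic flow with shear viscosity proportional to $\sqrt\rho$ and zero bulk viscosity. This is the endpoint of the Bresch--Desjardins family and the viscosity law of a gas of hard discs. No symmetry or smallness is imposed on the data. If the bulk modulus $\rho P'(\rho)$ is bounded at high density and comparable to $\rho^{-\kappa}$, $\kappa\ge0$, at low density, we prove that all $H^3$ data with strictly positive density generate unique global classical solutions. This covers liquids of constant bulk modulus and all generalized Chaplygin gases. For polytropic gases with any $\gamma\geq 1$, we prove that the velocity stays bounded in $W^{1,q}$ for all $2\le q<\infty$, so that no implosion occurs, and that the local classical solution extends to a global strong solution. Whether this extension stays classical is left open. The proofs combine a Cauchy--Riemann equation for the shear stress, Muckenhoupt bounds for all powers of the density, and a nonlinear commutator estimate for the effective velocity.
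\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A viscous barotropic fluid filling the plane is described by the compressible Navier--Stokes system (\textbf{CNS})
\begin{equation}\label{cns}
\begin{cases}
\rho_t+\diver(\rho u)=0,\\[2pt]
(\rho u)_t+\diver(\rho u\otimes u)+\nabla P(\rho)=\diver\big(2\mu(\rho)D(u)+\lambda(\rho)\diver u\,\mathbb I_2\big).
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the velocity, $P$ the pressure, and $D(u)=\frac12(\nabla u+(\nabla u)^\top)$. The physical constraints on the viscosities are $\mu>0$ and $\mu+\lambda\ge0$.

For power laws $\mu=a_1\rho^\delta$, the Bresch--Desjardins (BD) relation $\lambda=2(\rho\mu'-\mu)$ is compatible with these constraints exactly when $\delta\ge\frac12$. We treat the endpoint
\begin{equation}\label{visc}
\mu(\rho)=a_1\sqrt\rho,\qquad \lambda(\rho)=-a_1\sqrt\rho,\qquad a_1>0 .
\end{equation}
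It is the only member of the family with zero bulk viscosity $\mu+\lambda$, which is the value that kinetic theory gives for monatomic gases \cite{CC}. For hard discs, the shear viscosity is proportional to the square root of the temperature, and the temperature is proportional to $\rho$ along isentropes. Thus \eqref{visc} is what the usual isentropic reduction produces in this case. We prescribe
\begin{equation}\label{ic}
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad (\rho,u)\to(\bar\rho,0)\ \text{ as }|x|\to\infty,
\end{equation}
with a constant $\bar\rho>0$.

A central question for \eqref{cns} is whether large smooth data give global smooth solutions in more than one dimension. The answer depends on the viscosities. In three dimensions, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} for constant viscosities, and Chen--Liu--Zhu \cite{CLZ} for small $\delta$, constructed solutions that \emph{implode}: both the density and the velocity become unbounded in finite time.

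In the plane, Vaigant--Kazhikhov \cite{VK} proved global regularity when $\mu$ is constant and $\lambda=\rho^\beta$ with $\beta>3$. The exponent was lowered to $\beta>\frac43$ in \cite{HL}, to $\beta>1$ in \cite{FJLL}, and to $\beta=1$ in \cite{FHL,LLY}. These proofs use the constancy of $\mu$ to separate the effective viscous flux from the vorticity, and they control the density through the growth of the bulk viscosity.

When $\mu$ depends on $\rho$, the entropy of Bresch--Desjardins \cite{BD} leads to global weak solutions \cite{BVY,LX,VY}. Regularity for general large data has so far required symmetry. Spherically symmetric flows were treated by Huang--Meng--Zhang \cite{HMZ}, Lei \cite{Lei}, and Chen--Zhang--Zhu \cite{CZZ1,CZZ}. The last of these papers, which is our starting point, covers $\frac12<\delta<1$ in two dimensions. Huang--Lei--Meng \cite{HLM} then allowed swirl in a disc for $\frac12<\delta\le1$. In all of these works, the symmetry reduces the equation of the effective velocity $v=u+2\nabla\mu/\rho$ to a transport equation with lower-order sources.

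Without symmetry, three obstacles appear:
\begin{itemize}
\item the equation of $v$ contains second derivatives of $u$, and they cancel only in the $L^2$ estimate;
\item elliptic estimates for the viscous operator are needed before any modulus of continuity of $\mu$ is known;
\item the density may concentrate or vanish at any point.
\end{itemize}

We remove the symmetry assumption for the law \eqref{visc}. For pressures with controlled bulk modulus we obtain global classical solutions for arbitrary data. To our knowledge, this is the first such result for \eqref{cns} with a density-dependent shear viscosity. For polytropic gases we exclude implosion and construct global strong solutions, but we do not prove that the density stays bounded above and below.

The results are stated in \S\ref{s2}, and \S\ref{s3} contains two reformulations of the system and an outline of the method. In \S\ref{s4}--\S\ref{s5} we bound $\log\rho$ in $H^1$ and the velocity in $W^{1,q}$ for a general pressure. Pointwise bounds of the density are proved in \S\ref{s6}. The two theorems are deduced in \S\ref{s7} and \S\ref{s8}. Appendix \ref{appA} states the classical results that we use.

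\section{Main Theorems}\label{s2}

Function spaces are taken over $\R^2$. We assume throughout that
\begin{equation}\label{data}
\inf\rho_0>0,\qquad (\rho_0-\bar\rho,u_0)\in H^3 ,
\end{equation}
and that $P\in C^\infty(0,\infty)$. The hypotheses on $P$ are expressed through the bulk modulus
\[
K(\rho):=\rho P'(\rho).
\]
The following class is the one used in \cite{CZZ} for strictly positive densities.

\begin{mydef}\label{defreg}
A solution $(\rho,u)$ of \eqref{cns}--\eqref{ic} in $[0,T]\times\R^2$ is called regular if $\inf\rho>0$ and
\begin{gather*}
\rho-\bar\rho\in C([0,T];H^3),\qquad u\in C([0,T];H^3)\cap L^2(0,T;H^4),\\
u_t\in C([0,T];H^1)\cap L^2(0,T;H^2).
\end{gather*}
\end{mydef}

A regular solution is classical for $t>0$, by the Sobolev embedding and the interior Schauder estimates for \eqref{parab} below.

\subsection{Global Regular Solutions for Pressures with Controlled Bulk Modulus}
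Assume that there are $\kappa\ge0$ and $C_P\ge1$ such that
\begin{equation}\label{Pk}
0<K(\rho)\le C_P(1+\rho^{-\kappa})\ \text{ for }\rho>0,\qquad K(\rho)\ge C_P^{-1}\rho^{-\kappa}\ \text{ for }0<\rho\le1 .
\end{equation}

\begin{thm}\label{thm1}
Let \eqref{data} and \eqref{Pk} hold. For every $T>0$, problem \eqref{cns}--\eqref{ic} has a unique regular solution in $[0,T]\times\R^2$. In particular,
\[
C(T)^{-1}\le\rho(t,x)\le C(T)\qquad\text{for all }(t,x)\in[0,T]\times\R^2 .
\]
\end{thm}

\begin{rk}
Condition \eqref{Pk} holds for a liquid of constant bulk modulus, $P=A\log\rho$, and for the generalized Chaplygin gases $P=-A\rho^{-\kappa}$, $\kappa>0$, where $A>0$. It puts no restriction on $P$ in any compact range of densities, apart from $P'>0$. The lower bound in \eqref{Pk} plays the role of the cold pressure of \cite{BD2}, and an arbitrarily weak logarithmic one is enough.
\end{rk}

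\subsection{Global Strong Solutions for Polytropic Gases}
Now assume only that, for some $\nu\ge0$ and $C_P\ge1$,
\begin{equation}\label{Pg}
0<K(\rho)\le C_P(\rho^{\nu}+\rho^{-\nu})\qquad\text{for }\rho>0 .
\end{equation}
This includes $P=A\rho^\gamma$ for every $\gamma>0$, and it follows from \eqref{Pk} after enlarging $C_P$.

\begin{mydef}\label{defstrong}
A pair $(\rho,u)$ is called a global strong solution if, for all $T>0$, $q\in[2,\infty)$ and $s\in(1,2)$,
\begin{gather*}
\log(\rho/\bar\rho)\in L^\infty(0,T;H^1),\qquad u\in L^\infty(0,T;W^{1,q}),\\
\nabla^2u\in L^\infty(0,T;L^s+L^2),\qquad ((\log\rho)_t,u_t)\in L^\infty(0,T;L^2),
\end{gather*}
the initial data are attained, and \eqref{cns}--\eqref{visc} hold almost everywhere.
\end{mydef}

\begin{thm}\label{thm2}
Let \eqref{data} and \eqref{Pg} hold, and let $T^*\in(0,\infty]$ be the life span of the regular solution $(\rho,u)$.
\begin{enumerate}
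\item[(i)] For all finite $T\le T^*$, $a\in\R$ and $q\in[2,\infty)$,
\[
\sup_{0\le t<T}\big(\|\log(\rho/\bar\rho)\|_{H^1}+\|\rho^a-\bar\rho^a\|_{L^q}+\|u\|_{W^{1,q}}\big)<\infty .
\]
In particular, $u$ stays bounded in $C^\alpha$ for every $\alpha<1$, and no implosion occurs.
\item[(ii)] If $T^*<\infty$, then $\sup_{0\le t<T^*}\|\log\rho(t)\|_{L^\infty}=\infty$.
\item[(iii)] There is a global strong solution that coincides with $(\rho,u)$ for $t<T^*$.
\end{enumerate}
\end{thm}

\begin{rk}
For $P'=A\rho^{\gamma-1}$, Theorem \ref{thm1} gives $T^*=\infty$ when $\gamma\le0$. For $\gamma>0$, and in particular for the hard-disc exponent $\gamma=2$, we prove neither that $T^*=\infty$ nor that the strong solution is unique after $T^*$. Theorem \ref{thm2} leaves only one kind of singularity: $\log\rho$ becomes unbounded while remaining bounded in $H^1$.
\end{rk}

\section{Notations, Reformulations, and Main Strategies}\label{s3}

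\subsection{Notations}
Replacing $(t,\rho,u,P)$ by $(a_1\bar\rho^{-1/2}t,\ \rho/\bar\rho,\ \bar\rho^{1/2}u/a_1,\ (P-P(\bar\rho))/a_1^2)$, we may assume that $a_1=\bar\rho=1$ and $P(1)=0$.

We write $\|\cdot\|_q$ for the $L^q$ norm, $q'$ for the conjugate exponent, and $\int$ for $\int_{\R^2}\mathrm dx$. The mean of $g$ over a square $Q$ is $\langle g\rangle_Q$. The Riesz transforms are $R_1,R_2$, and $\mathbb P$ is the Leray projection onto divergence-free fields. We set $\dot g=g_t+u\cdot\nabla g$, $\nabla^\perp=(-\partial_2,\partial_1)$, and
\[
\mu=\sqrt\rho=e^f,\qquad z=\dot u,\qquad \omega=\partial_1u_2-\partial_2u_1,\qquad Su=2D(u)-\diver u\,\mathbb I_2 .
\]

In \S\ref{s4}--\S\ref{s6} we fix $\bar T<\infty$ and a regular solution on $[0,T]$ with $T\le\bar T$. The letter $C$ denotes constants depending only on $\bar T$, $C_P$, $\nu$ (or $\kappa$), $\inf_{[1/2,2]}K$, $\inf\rho_0$, $\|(\rho_0-1,u_0)\|_{H^3}$, and the exponents in the inequality at hand. They do not depend on $T$.

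For a regular solution, $f\in C([0,T];H^3)\cap C^1([0,T];H^2)$. Differentiating the momentum equation in time gives $z\in C([0,T];H^1)\cap L^2(0,T;H^2)$ and $z_t\in L^2(0,T;L^2)$. This justifies the integrations by parts below.

\subsection{Two Reformulations}
The system implies
\begin{equation}\label{sys}
\dot f=-\tfrac12\diver u,\qquad \dot P=-K\diver u,\qquad \rho z+\nabla P=\diver(\mu Su).
\end{equation}

\subsubsection{The shear stress}
Identify $u$ with $u_1+\mathrm iu_2$, and let $\partial=\frac12(\partial_1-\mathrm i\partial_2)$ and $\dbar=\frac12(\partial_1+\mathrm i\partial_2)$. The matrix $Su$ is symmetric and trace free, and $(Su)_{11}+\mathrm i(Su)_{12}=2\dbar u$. Hence $|Su|^2=8|\dbar u|^2$, and the momentum equation becomes
\begin{equation}\label{CR}
2\partial\Sigma=\rho z+2\dbar P,\qquad \Sigma:=2\mu\dbar u .
\end{equation}
We split
\begin{equation}\label{split}
\Sigma=\Sigma_0+\Sigma_P,\qquad \Sigma_P:=4\dbar^2\Delta^{-1}P,\qquad\text{so that}\qquad 2\partial\Sigma_0=\rho z .
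\end{equation}
The operator $4\dbar^2\Delta^{-1}$ is a linear combination of the $R_iR_j$ and an isometry of $H^1$. We also record that
\begin{equation}\label{second}
2\mu\nabla\dbar u=\nabla\Sigma-\Sigma\nabla f .
\end{equation}

\subsubsection{The effective velocity}
Set
\[
w=\frac{2\nabla\mu}{\rho}=\frac{2\nabla f}{\mu}=-2\nabla\mu^{-1},\qquad v=u+w,\qquad\text{so that}\qquad \nabla P=K\mu w .
\]
Differentiating $\mu_t+\diver(\mu u)=\frac12\mu\diver u$ gives
\[
\rho\dot w_i=2\big(\partial_t\partial_i\mu+\partial_j(u_j\partial_i\mu)\big)=-2\partial_j(\mu\partial_iu_j)+\partial_i(\mu\diver u).
\]
Adding the momentum equation, we obtain the BD form of the system:
\begin{equation}\label{veq}
\rho\dot v+K\mu w=\nabla^\perp(\mu\omega).
\end{equation}

\subsection{Main Strategies}

\subsubsection{Powers of the density as weights}
At the endpoint, the BD entropy controls $\|\nabla\log\rho\|_2$. This norm is unchanged by dilations and by multiplying $\rho$ by a constant. By Trudinger's inequality, every power of $\rho$ is then a Muckenhoupt weight with uniform bounds. Exponential integrability and an $A_2$ bound were derived in this way by Choi--Shvydkoy \cite{CS}, in their study of weak solutions of a kinetic--fluid model.

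\subsubsection{Estimates of the velocity}
Since the viscous stress is trace free, it has only two components, and \eqref{CR} determines them. The velocity is then recovered from $\dbar u=\Sigma/(2\mu)$. Both equations have constant coefficients, so no continuity of $\mu$ is needed. We insert this into the two energy functionals of Hoff \cite{Hoff}. The powers of $\mu$ match exactly, and the estimates close for large data as in two-dimensional incompressible flow; compare Desjardins \cite{Des}.

\subsubsection{Pointwise bounds of the density}
We estimate $w$ in $L^{2+\eps}$. The right side of \eqref{veq} is divergence free and $\mu w$ is a gradient. A weighted form of the commutator estimate of Iwaniec--Sbordone \cite{IS} therefore gains a factor $\eps$, which multiplies $\|\Sigma\|_\infty$. When $K$ is bounded, $\|\Sigma\|_\infty$ is at most of order $\eps^{-1/2}|\log\eps|$, so the damping $K\mu w$ absorbs this term for small $\eps$. For $\kappa>0$, the additional growth of $\Sigma$ is compensated by the dissipation in the BD entropy.

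\section{Global Uniform Bound of $\log\rho$ and Weighted Inequalities}\label{s4}

In this section and the next, only \eqref{Pg} is assumed. Define
\[
\cA(t)=\int\mu|\nabla u|^2,\qquad \cB(t)=\int\rho|z|^2,\qquad \cD(t)=\int K\mu|w|^2=4\int K\mu^{-1}|\nabla f|^2 .
\]

\subsection{The Basic Estimates}

\begin{lem}\label{basic}
For $t\in[0,T]$,
\[
\|\mu u(t)\|_2+\|f(t)\|_{H^1}+\int_0^t\Big(\int\mu|Su|^2+\cD\Big)\dd t'\le C .
\]
\end{lem}

\begin{proof}
Let $\Pi(\rho)=\rho\int_1^\rho P(s)s^{-2}\dd s$. Then $\Pi(1)=\Pi'(1)=0$ and $\Pi''=K/\rho^2$, so $\Pi\ge C^{-1}\min\{f^2,1\}$. Also $\ddt\int\Pi=-\int P\diver u$. We test the momentum equation with $u$ and \eqref{veq} with $v$. Since $v$ and $u$ have the same curl,
\begin{align*}
\ddt\int\Big(\frac12\rho|u|^2+\Pi\Big)+\frac12\int\mu|Su|^2&=0,\\
\ddt\int\Big(\frac12\rho|v|^2+\Pi\Big)+\int\mu\omega^2+\cD&=0 .
\end{align*}
As $4|\nabla f|^2=\rho|v-u|^2$, this gives every bound except that of $\|f\|_2$.

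Let $\Omega_t=\{x:|f(t,x)|>1\}$. We know that $|\Omega_t|+\int\min\{f^2,1\}\le C$. The Sobolev inequality gives
\[
\|(|f|-1)_+\|_2\le C\|\nabla f\|_{L^1(\Omega_t)}\le C|\Omega_t|^{1/2}\|\nabla f\|_2\le C,
\]
and hence $\|f\|_2\le C$.
\end{proof}

\begin{lem}\label{powers}
Let $a,b,c\in\R$ and $2\le q<r<\infty$. For $t\in[0,T]$,
\begin{gather}
\int_{\Omega_t}\mu^a+\|\mu^a-1\|_q+\|\mu^aP\|_q\le C,\label{pow}\\
\|\mu^ag\|_q\le C\big(\|\mu^bg\|_q+\|\mu^cg\|_r\big)\quad\text{for every }g .\label{change}
\end{gather}
\end{lem}

\begin{proof}
Expanding the exponential and using Lemmas \ref{basic} and \ref{trud}, we get $\|fe^{k|f|}\|_q\le C$ for every $k\ge0$. This implies \eqref{pow}, because $|P|\le C|f|e^{2\nu|f|}$ by \eqref{Pg}. Outside $\Omega_t$, every power of $\mu$ is comparable to $1$. On $\Omega_t$, we use $\|\mu^ag\|_{L^q(\Omega_t)}\le\|\mu^{a-c}\|_{L^{qr/(r-q)}(\Omega_t)}\|\mu^cg\|_r$. This proves \eqref{change}.
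\end{proof}

\subsection{Weighted Inequalities}
A positive continuous function $W$ is called a \emph{$\Lambda$-weight} if $W$ and $1/W$ are bounded and $\|\nabla\log W\|_2\le\Lambda$. The bounds of $W^{\pm1}$ only make the norms finite and never enter a constant. By Lemma \ref{basic}, each $\mu^a$ is a $C$-weight.

\begin{lem}\label{weights}
Let $W$ be a $\Lambda$-weight and $1<q<\infty$. Then
\begin{align}
\|WR_iR_jg\|_q&\le C\|Wg\|_q&&\text{for }g\in L^q,\label{CZ}\\
\|W\nabla g\|_q&\le C\min\{\|W\partial g\|_q,\|W\dbar g\|_q\}&&\text{for }g\in H^1(\R^2;\mathbb C),\label{korn}
\end{align}
where $C$ depends only on $(\Lambda,q)$ and is uniform for $q$ in compact subsets of $(1,\infty)$. Moreover, for $a,b\in\R$, $q\in[2,\infty)$ and $g\in H^1$,
\begin{equation}\label{GN}
\int\mu^{(q-2)a+2b}|g|^q\le C\|\mu^a\nabla g\|_2^{q-2}\|\mu^bg\|_2^2 .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{trud}, for all squares $Q$ and all $k\in\R$,
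\[
\langle W^k\rangle_Q\le C(k,\Lambda)\exp\big(k\langle\log W\rangle_Q\big).
\]
Thus both conditions of Lemma \ref{muck} hold with bounds depending only on $(\Lambda,q)$, and \eqref{CZ} follows. The uniformity in $q$ is the Riesz--Thorin theorem for $g\mapsto WR_iR_j(W^{-1}g)$. Inequality \eqref{korn} follows from \eqref{CZ} and
\[
\partial_jg=4\partial_j\partial\Delta^{-1}\dbar g=4\partial_j\dbar\Delta^{-1}\partial g .
\]

Denote the left side of \eqref{GN} by $I_q$. The function $G=|g|^{1+q/4}$ belongs to $W^{1,4/3}$, so $G\le C|x|^{-1}*|\nabla G|$. Take $W^4=\mu^{(q+2)a+2b}$. Lemma \ref{muck}(ii) and the H\"older inequality give
\[
I_{q+4}=\|WG\|_4^4\le C\big\|W|g|^{q/4}\nabla g\big\|_{4/3}^4\le C\|\mu^a\nabla g\|_2^4\,I_q .
\]
This proves \eqref{GN} for $q=2,6,10,\dots$, and the H\"older inequality gives the remaining $q$.
\end{proof}

In particular, \eqref{korn} is a weighted Korn inequality for the trace-free operator $S$:
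\begin{equation}\label{kornS}
\int\mu|\nabla g|^2\le C\int\mu|Sg|^2\quad\text{for }g\in H^1(\R^2;\R^2).
\end{equation}
Together with Lemma \ref{basic}, it yields
\begin{equation}\label{intA}
\int_0^T\cA\dd t\le C .
\end{equation}

\section{Global Uniform Estimates of the Velocity}\label{s5}

\subsection{The First-Order Estimate}
The next inequality replaces the elliptic estimates for the viscous operator.

\begin{lem}\label{key}
For $q\in[2,\infty)$ and $t\in[0,T]$,
\begin{equation}\label{keyineq}
\int\mu|\nabla u|^q\le C(1+\cA)\big(1+\cB^{\frac{q-2}2}\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{CZ} and \eqref{pow},
\begin{equation}\label{SigP}
\|\mu^a\Sigma_P\|_q\le C\qquad\text{for all }a\in\R,\ q\in[2,\infty).
\end{equation}
Hence $\|\mu^{-1/2}\Sigma_0\|_2^2\le C(1+\cA)$. By \eqref{split} and \eqref{korn}, $\|\mu^{-1}\nabla\Sigma_0\|_2^2\le C\cB$. We now apply \eqref{korn} to $u$, and then \eqref{GN} to $\Sigma_0$ with $(a,b)=(-1,-\frac12)$:
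\[
\int\mu|\nabla u|^q\le C\int\mu^{1-q}|\Sigma|^q\le C+C\int\mu^{1-q}|\Sigma_0|^q\le C+C(1+\cA)\cB^{\frac{q-2}2}.\qedhere
\]
\end{proof}

The pressure terms are of lower order. Indeed, for $a\in\R$, $j\in\{1,2\}$ and $q>2$,
\begin{equation}\label{lower}
\int\mu^a(|P|+K)^j|\nabla u|^2\le C\Big(1+\cA+\int\mu|\nabla u|^q\Big).
\end{equation}
Outside $\Omega_t$ the coefficient is at most $C\mu$, and on $\Omega_t$ we use the Young inequality and \eqref{pow}.

\begin{lem}\label{first}
We have $\displaystyle\sup_{[0,T]}\cA+\int_0^T\cB\dd t\le C$.
\end{lem}

\begin{proof}
Testing the momentum equation with $z$ gives
\[
\cB=-\int\mu Su:\nabla z+\int P\diver z .
\]
Note that $\partial_jz_i=(\partial_ju_i)^{\displaystyle\cdot}+\partial_ju_k\partial_ku_i$ and $\int\dot g=\ddt\int g-\int g\diver u$. With \eqref{sys}, these identities yield
\[
\ddt\int\Big(\frac14\mu|Su|^2-P\diver u\Big)+\cB\le C\int\mu|\nabla u|^3+C\int(|P|+K)|\nabla u|^2 .
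\]
By \eqref{pow}, $|\int P\diver u|\le C\cA^{1/2}$. So, by \eqref{kornS}, adding a large constant to the integral on the left produces a function $\mathcal E$ with $C^{-1}(1+\cA)\le\mathcal E\le C(1+\cA)$. By \eqref{keyineq} and \eqref{lower} with $q=3$,
\[
\mathcal E'+\cB\le C(1+\cA)(1+\cB^{1/2})\le\tfrac12\cB+C(1+\cA)\mathcal E .
\]
The Gr\"onwall inequality and \eqref{intA} finish the proof.
\end{proof}

\subsection{Estimates of the Acceleration}

\begin{lem}\label{acc}
There is $\beta_0\in(0,\frac14]$, depending on the same quantities as $C$, such that for $t\in[0,T]$,
\begin{gather}
\int\rho|z|^p\le C\quad\text{uniformly for }p\in[2,2+\beta_0],\label{zp}\\
\|\mu^au\|_q+\|\mu^a\nabla u\|_q+\|\mu^az\|_2\le C\quad\text{for }a\in\R,\ q\in[2,\infty),\label{uq}\\
\|\Sigma_0\|_\infty\le C .\label{S0}
\end{gather}
\end{lem}

\begin{proof}
\textbf{1. The equation of $z$.} Let $\mathbb T=\mu Su-P\mathbb I_2$, so that $\rho z_i=\partial_j\mathbb T_{ij}$. Applying $\partial_t+\diver(u\,\cdot)$ gives
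\[
\rho\dot z_i=\partial_j\big(\dot{\mathbb T}_{ij}+\mathbb T_{ij}\diver u-\mathbb T_{ik}\partial_ku_j\big).
\]
By \eqref{sys}, this has the form
\begin{equation}\label{zeq}
\rho\dot z=\diver(\mu Sz+\mathcal R),\qquad |\mathcal R|\le C\big(\mu|\nabla u|^2+(|P|+K)|\nabla u|\big).
\end{equation}
For $\beta\in[0,\frac14]$, put $J=\int\mu|z|^\beta|\nabla z|^2$. Testing \eqref{zeq} with $|z|^\beta z$ gives
\[
\frac1{2+\beta}\ddt\int\rho|z|^{2+\beta}+\frac12\int\mu|z|^\beta|Sz|^2\le C\beta J+C\int|\mathcal R||z|^\beta|\nabla z| .
\]
The field $g=|z|^{\beta/2}z$ satisfies $|\nabla g|\ge|z|^{\beta/2}|\nabla z|$ and $|Sg|\le|z|^{\beta/2}(|Sz|+C\beta|\nabla z|)$. Hence \eqref{kornS} gives
\[
J\le C\int\mu|z|^\beta|Sz|^2+C\beta^2J .
\]
None of these constants depends on $\beta$. So there is $\beta_0>0$ such that, for $\beta\in[0,\beta_0]$,
\begin{equation}\label{zbeta}
\ddt\int\rho|z|^{2+\beta}\le C\int\mu^{-1}|\mathcal R|^2|z|^\beta .
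\end{equation}
The momentum equation and \eqref{data} give $\|z(0)\|_2+\|z(0)\|_3\le C$.

\smallskip
\textbf{2. The case $\beta=0$.} By \eqref{keyineq} and \eqref{lower} with $q=4$, and by Lemma \ref{first}, inequality \eqref{zbeta} becomes $\cB'\le C(1+\cB)$. Hence $\cB\le C$. Then \eqref{keyineq} and \eqref{change} bound $\|\mu^a\nabla u\|_q$ for all $a$ and all $q\ge2$. The same bounds for $u$ follow from \eqref{GN} with $(a,b)=(\frac12,1)$, Lemma \ref{basic}, and \eqref{change}. Since $|P|+K\le C(\mu^{2\nu+1}+\mu^{-2\nu-1})$, we also get $\|\mu^a\mathcal R\|_q\le C$ for all $a$ and all $q\ge2$.

\smallskip
\textbf{3. The case $\beta=\beta_0$.} With $q=2+\beta_0$, the Young inequality gives
\[
\int\mu^{-1}|\mathcal R|^2|z|^{\beta_0}\le\int\rho|z|^q+\int\mu^{-\frac q2-\beta_0}|\mathcal R|^q\le\int\rho|z|^q+C .
\]
Thus \eqref{zbeta} yields \eqref{zp} for $p=2+\beta_0$, and hence for all $p\in[2,2+\beta_0]$. By \eqref{change}, $\|\mu^az\|_r\le C$ for $r=2$ and for $r=2+\frac12\beta_0$. This completes \eqref{uq}. For the second value of $r$, \eqref{split}, \eqref{korn}, \eqref{SigP} and \eqref{uq} give $\|\Sigma_0\|_{W^{1,r}}\le C$, which implies \eqref{S0}.
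\end{proof}

\section{Global Upper and Lower Bounds of the Density}\label{s6}

We now assume \eqref{Pk}. Let $0<\eps\le\beta_0$, and set
\[
p=2+\eps,\qquad Y(t)=\int\rho|w|^p=2^p\int\mu^{-\eps}|\nabla f|^p,\qquad \theta=\frac{2\kappa}{1+2\kappa}\in[0,1).
\]
Up to the proof of Lemma \ref{dens}, all constants $C$ are independent of $\eps$.

\subsection{A Weighted Commutator Estimate}
Without weights, the next lemma is due to Iwaniec--Sbordone \cite{IS}. We follow their argument with the Schwarz lemma, which goes back to Rochberg--Weiss \cite{RW}.

\begin{lem}\label{comm}
Let $W$ be a $\Lambda$-weight. Then
\[
\big\|W^{1/p'}\mu^{-1}\,\mathbb P(\mu|w|^\eps w)\big\|_{p'}\le C\eps\Big(\int W|w|^p\Big)^{1/p'},
\]
where $C$ also depends on $\Lambda$.
\end{lem}

\begin{proof}
The only properties of $w$ that we use are $w\in L^2\cap L^\infty$ and $\mathbb P(\mu w)=0$. By homogeneity we may therefore assume $\int W|w|^p=1$. Let $\zeta$ be a simple vector function with bounded support and $\|\zeta\|_p=1$. For $\sigma\in\mathbb C$ with $|\sigma|<\frac12$, define
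\[
\Xi(\sigma)=\int W^{\frac{1+\sigma}p}\mu^{-1}\,\mathbb P(\mu|w|^\sigma w)\cdot|\zeta|^{\eps-\sigma}\zeta ,
\]
where $|w|^\sigma w$ and $|\zeta|^{\eps-\sigma}\zeta$ are zero wherever $w$ and $\zeta$, respectively, vanish. The map $\sigma\mapsto\mu|w|^\sigma w$ is holomorphic with values in $L^5$, so $\Xi$ is holomorphic. Moreover, $\Xi(0)=0$.

Let $q=p/(1+\operatorname{Re}\sigma)\in[\frac43,5]$, so that $q'=p/(1+\eps-\operatorname{Re}\sigma)$. By the H\"older inequality and \eqref{CZ} with the weight $W^{1/q}\mu^{-1}$,
\[
|\Xi(\sigma)|\le C\big\|W^{1/q}|w|^{1+\operatorname{Re}\sigma}\big\|_q\,\big\||\zeta|^{1+\eps-\operatorname{Re}\sigma}\big\|_{q'}=C .
\]
The Schwarz lemma gives $|\Xi(\eps)|\le2C\eps$. Since $(1+\eps)/p=1/p'$, taking the supremum over $\zeta$ proves the claim.
\end{proof}

\subsection{The $L^{2+\eps}$-Estimate of the Density Gradient}

\begin{lem}\label{Yineq}
For almost every $t\in(0,T)$,
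\[
\frac1pY'+\int K\mu|w|^p\le C\eps\int\big(1+\rho^{-\kappa}+\|\Sigma\|_\infty\big)\mu|w|^p+C(1+Y).
\]
\end{lem}

\begin{proof}
Write \eqref{veq} as $\rho\dot w+K\mu w=\nabla^\perp(\mu\omega)-\rho z$ and test with $|w|^\eps w$. Since $w\cdot\nabla^\perp\mu=0$,
\begin{equation}\label{Yid}
\frac1pY'+\int K\mu|w|^p=\int\mu|w|^\eps w\cdot\nabla^\perp\omega-\int\rho|w|^\eps w\cdot z .
\end{equation}
By \eqref{zp}, the last term is at most $C(1+Y)$. For the other one, we use the weight
\[
W=\rho+\mu\big(1+\rho^{-\kappa}+\|\Sigma\|_\infty\big).
\]
At a fixed time, $W$ is a combination of $e^{2f}$, $e^f$ and $e^{(1-2\kappa)f}$ with positive coefficients. Hence $|\nabla\log W|\le(2+2\kappa)|\nabla f|$, and $W$ is a $C$-weight whatever the size of $\|\Sigma\|_\infty$.

Let $I=\int W|w|^p$. Since $\nabla^\perp\omega\in H^1$ is divergence free, Lemma \ref{comm} gives
\[
\int\mu|w|^\eps w\cdot\nabla^\perp\omega=\int\mathbb P(\mu|w|^\eps w)\cdot\nabla^\perp\omega\le C\eps I^{1/p'}\big\|W^{-1/p'}\mu\nabla\omega\big\|_p .
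\]
We apply \eqref{korn} to the first derivatives of $u$, use \eqref{second}, and then apply \eqref{korn} to $\Sigma$ together with \eqref{CR}:
\begin{align*}
\big\|W^{-1/p'}\mu\nabla\omega\big\|_p&\le C\big\|W^{-1/p'}\big(|\nabla\Sigma|+\|\Sigma\|_\infty\mu|w|\big)\big\|_p\\
&\le C\big\|W^{-1/p'}\big(\rho|z|+(K+\|\Sigma\|_\infty)\mu|w|\big)\big\|_p\\
&\le C\big(\|\rho^{1/p}z\|_p+I^{1/p}\big).
\end{align*}
In the last line we used $\rho\le W$ and $(K+\|\Sigma\|_\infty)\mu\le CW$, the latter by \eqref{Pk}. By \eqref{zp}, the first term on the right of \eqref{Yid} is therefore at most $C\eps(1+I)$. Inserting the definition of $W$ finishes the proof.
\end{proof}

\subsection{A Pointwise Bound of the Shear Stress}
Set
\[
N=\big\lceil\eps^{-1}|\log\eps|^2\big\rceil,\qquad \tau_\eps=\eps^{-1}2^{-\eps N/3},\qquad \eta_\eps=\eps N^{\max\{\theta,1/2\}} .
\]
As $\eps\to0$, we have $\tau_\eps\to0$, and $\eta_\eps\to0$ because $\theta<1$. By Lemma \ref{BG},
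\begin{equation}\label{log}
\|g\|_\infty\le C\sqrt N\|g\|_{H^1}+C\tau_\eps\|\nabla g\|_p .
\end{equation}

\begin{lem}\label{stress}
For every $M\ge1$ there is $\eps_M>0$ with the following property. If $\eps\le\eps_M$, and if $Y(t)\le M$ and $\eps\|f(t)\|_\infty\le1$ at some time $t$, then at that time
\[
\|\nabla f\|_p\le M,\qquad \eps\|f\|_\infty\le\tfrac12,\qquad \eps\|\Sigma\|_\infty\le C\eta_\eps(1+\cD)^\theta ,
\]
where $C$ does not depend on $M$.
\end{lem}

\begin{proof}
\textbf{1. The density.} Since $\mu^\eps\le e$, we have $\|\nabla f\|_p^p\le2^{-p}eY\le M$, and so $\|\nabla f\|_p\le M$. We take $\eps_M$ so small that $\tau_\eps M\le1$. Then \eqref{log} and Lemma \ref{basic} give $\|f\|_\infty\le C\sqrt N$. After reducing $\eps_M$, this implies $\eps\|f\|_\infty\le\frac12$.

By the lower bound in \eqref{Pk} and Lemma \ref{basic},
\begin{equation}\label{cold}
\int\mu^{-1-2\kappa}|\nabla f|^2\le C(1+\cD).
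\end{equation}
Thus $G=\mu^{-\frac12-\kappa}$ satisfies $\|G-1\|_{H^1}^2\le C(1+\cD)$, by \eqref{pow}. Also $\|\nabla G\|_p\le CM\|G\|_\infty$. By \eqref{log},
\[
\|G\|_\infty\le1+C\sqrt{N(1+\cD)}+C\tau_\eps M\|G\|_\infty .
\]
Reducing $\eps_M$ again, we absorb the last term. Since $\mu\to1$ at infinity,
\begin{equation}\label{mumin}
1\le\|\mu^{-1}\|_\infty^{1+2\kappa}\le CN(1+\cD).
\end{equation}

\smallskip
\textbf{2. The pressure.} By \eqref{Pk}, $|\nabla P|\le C(1+\mu^{-2\kappa})|\nabla f|$. Hence, by \eqref{mumin},
\[
\|\nabla P\|_p\le CMN^\theta(1+\cD)^\theta .
\]
If $\kappa\le\frac12$, then $2\theta\le1$ and $4\kappa=2\theta(1+2\kappa)$. The H\"older inequality for the measure $|\nabla f|^2\mathrm dx$ and \eqref{cold} give
\[
\|\nabla P\|_2^2\le C(1+\cD)^{2\theta}.
\]
If $\kappa\ge\frac12$, then \eqref{cold}--\eqref{mumin} give
\[
\|\nabla P\|_2^2\le C\|\mu^{-1}\|_\infty^{2\kappa-1}(1+\cD)\le CN^{2\theta-1}(1+\cD)^{2\theta}.
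\]
Now $\|\Sigma_P\|_{H^1}=\|P\|_{H^1}\le C+\|\nabla P\|_2$ and $\|\nabla\Sigma_P\|_p\le C\|\nabla P\|_p$. In both cases, \eqref{log} and $\tau_\eps M\le1$ yield
\[
\|\Sigma_P\|_\infty\le CN^{\max\{\theta,1/2\}}(1+\cD)^\theta .
\]
Together with \eqref{S0}, this proves the last assertion.
\end{proof}

\subsection{Closing the Estimates}

\begin{lem}\label{dens}
There are $p\in(2,2+\beta_0]$ and $C$, both independent of $T\le\bar T$, such that
\[
\|f(t)\|_\infty+\|\nabla f(t)\|_p\le C\qquad\text{for }t\in[0,T].
\]
\end{lem}

\begin{proof}
We use two pointwise inequalities. The first follows from \eqref{Pk} by treating $\rho\le1$ and $\rho\ge1$ separately:
\[
\mu(1+\rho^{-\kappa})\le C(\rho+K\mu).
\]
The second follows from $\mu=\rho^\theta(\mu\rho^{-\kappa})^{1-\theta}$ and the Young inequality:
\[
(1+\cD)^\theta\mu\le(1+\cD)\rho+\mu\rho^{-\kappa}.
\]
Suppose that the hypotheses of Lemma \ref{stress} hold at time $t$. Then Lemma \ref{Yineq} gives
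\[
\frac1pY'+\int K\mu|w|^p\le C(\eps+\eta_\eps)\int K\mu|w|^p+C(1+\eta_\eps)(1+\cD)(1+Y).
\]
So there are $\eps_0>0$ and $C_1\ge1$, independent of $M$ and $\eps$, such that
\begin{equation}\label{final}
Y'\le C_1(1+\cD)(1+Y)
\end{equation}
at almost every such time, provided $\eps\le\min\{\eps_0,\eps_M\}$. Enlarging $C_1$, we may also assume that $1+Y(0)\le C_1$ for all $\eps\le\beta_0$ and, by Lemma \ref{basic}, that $\int_0^T(1+\cD)\dd t\le C_1$.

First put $M=2C_1\exp(C_1^2)$. Then fix $\eps\le\min\{\beta_0,\eps_0,\eps_M\}$ with $\eps\|f(0)\|_\infty\le\frac12$. Let $[0,T_1]\subset[0,T]$ be the largest interval on which $Y\le M$ and $\eps\|f\|_\infty\le1$. On this interval, \eqref{final} gives $Y\le M/2$, and Lemma \ref{stress} gives $\eps\|f\|_\infty\le\frac12$. Both quantities are continuous in time, so $T_1=T$. Therefore $\|f\|_\infty\le\eps^{-1}$ and $\|\nabla f\|_p\le M$ on $[0,T]$.
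\end{proof}

\section{Global Well-Posedness of Regular Solutions}\label{s7}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{local}, there is a unique regular solution on a maximal interval $[0,T^*)$. Suppose that $T^*<\infty$, and take $\bar T=T^*$. The bounds below are uniform for $t<T^*$. From now on, $C$ may also depend on the exponent $p$ of Lemma \ref{dens} and on higher derivatives of $P$ in a compact range of densities.

\smallskip
\textbf{1. The Lipschitz bound.} By Lemmas \ref{basic}, \ref{acc} and \ref{dens},
\[
C^{-1}\le\rho\le C,\qquad \|\nabla f\|_{L^2\cap L^p}+\|z\|_{L^2\cap L^p}\le C .
\]
Then \eqref{CR} gives $\|\nabla\Sigma\|_{L^2\cap L^p}\le C$, and so $\|\Sigma\|_\infty\le C$. By \eqref{second} and \eqref{uq},
\begin{equation}\label{lip}
\|u\|_{H^2}+\|\nabla^2u\|_p+\|u\|_{W^{1,\infty}}\le C .
\end{equation}

\smallskip
\textbf{2. The $H^3$ bound.} Let $X=1+\|\nabla^3f\|_2^2+\|\nabla^3u\|_2^2$, which is comparable to $1+\|(f,u)\|_{H^3}^2$. Define $r\in(2,\infty)$ by $\frac1p+\frac1r=\frac12$. For any $\eta>0$ and $g\in H^3$,
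\begin{equation}\label{interp}
\|\nabla^3u\|_r\le\eta\|\nabla^4u\|_2+C_\eta X^{1/2},\qquad \|\nabla^2g\|_r\le C\|g\|_{H^3}.
\end{equation}
The third-order energy estimate for $\dot f=-\frac12\diver u$ reads
\begin{align*}
\ddt\|\nabla^3f\|_2^2&\le C\|\nabla^3f\|_2\big(\|\nabla u\|_\infty\|\nabla^3f\|_2+\|\nabla^2u\|_p\|\nabla^2f\|_r\\
&\hspace{28mm}+\|\nabla^3u\|_r\|\nabla f\|_p+\|\nabla^4u\|_2\big)\\
&\le CX+CX^{1/2}\|\nabla^4u\|_2 .
\end{align*}
Since $\diver(Su)=\Delta u$, the momentum equation can be written as
\begin{equation}\label{parab}
u_t-\mu^{-1}\Delta u=-u\cdot\nabla u-Su\,\nabla\mu^{-1}-\nabla h,\qquad h=\int_1^\rho\frac{P'(s)}s\dd s .
\end{equation}
As $f$ is bounded, the composition estimate gives $\|(\mu^{-1}-1,h)\|_{H^3}\le CX^{1/2}$. We apply $\nabla^2$ to \eqref{parab} and test with $-\Delta\nabla^2u$:
\begin{align*}
\ddt\|\nabla^3u\|_2^2+C^{-1}\|\nabla^4u\|_2^2&\le C\big(\|\nabla\mu^{-1}\|_p\|\nabla^3u\|_r+\|\nabla^2\mu^{-1}\|_r\|\nabla^2u\|_p\\
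&\qquad+\|\nabla^3\mu^{-1}\|_2\|\nabla u\|_\infty+\|u\|_{W^{1,\infty}}\|u\|_{H^3}+\|\nabla^3h\|_2\big)^2 .
\end{align*}
Adding the two estimates and using \eqref{lip}--\eqref{interp} with $\eta$ small, we get $X'\le CX$.

Hence $\|(\rho-1,u)\|_{H^3}$ and $\|\rho^{-1}\|_\infty$ are bounded on $[0,T^*)$. Lemma \ref{local}, applied at a time close to $T^*$, extends the solution beyond $T^*$. This contradiction shows that $T^*=\infty$.
\end{proof}

\section{Global Strong Solutions for Polytropic Gases}\label{s8}

\begin{proof}[Proof of Theorem \ref{thm2}]
Part (i) is contained in Lemmas \ref{basic}, \ref{powers} and \ref{acc}.

\smallskip
\textbf{1. Truncation of the pressure.} For $j\ge2$, choose $\chi_j\in C_{\rm c}^\infty((0,\infty);[0,1])$ equal to $1$ on $[j^{-1},j]$, and set
\[
K_j=\chi_jK+(1-\chi_j)C_P,\qquad P_j(\rho)=\int_1^\rho\frac{K_j(s)}s\dd s .
\]
Then $P_j=P$ on $[j^{-1},j]$. Each $K_j$ satisfies \eqref{Pk} with $\kappa=0$ and a constant depending on $j$. So Theorem \ref{thm1} provides a global regular solution $(\rho_j,u_j)$ with pressure $P_j$ and data $(\rho_0,u_0)$. On the other hand, $K_j$ satisfies \eqref{Pg} with the original $(C_P,\nu)$ and equals $K$ on $[\frac12,2]$. Hence all estimates of \S\ref{s4}--\S\ref{s5} hold uniformly in $j$.

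By uniqueness, $(\rho_j,u_j)=(\rho,u)$ on every interval $[0,T]$, $T<T^*$, on which $j^{-1}\le\rho\le j$. Suppose that $T^*<\infty$ and that $\log\rho$ is bounded on $[0,T^*)\times\R^2$. Then a single $j$ works for all $T<T^*$, so the $H^3$ norm of $(\rho-1,u)$ stays bounded. By Lemma \ref{local}, this contradicts the maximality of $T^*$. This proves (ii).

\smallskip
\textbf{2. Uniform bounds.} Fix a finite time interval and drop the index $j$. By Lemma \ref{basic} and \eqref{uq}, $f$ is bounded in $H^1$ and $u$ is bounded in $W^{1,q}$, $2\le q<\infty$. Consequently,
\[
f_t=-u\cdot\nabla f-\tfrac12\diver u\qquad\text{and}\qquad u_t=z-u\cdot\nabla u
\]
are bounded in $L^2$.

Let $1<s<s_1<2$. Splitting $\R^2$ into $\Omega_t$ and its complement and using \eqref{pow}, we see that multiplication by any power of $\mu$ is bounded from $L^2$ to $L^{s_1}+L^2$, and from $L^{s_1}+L^2$ to $L^s+L^2$. Thus $\rho z+2\dbar P$ is bounded in $L^{s_1}+L^2$, and so is $\nabla\Sigma$, by \eqref{CR}. Moreover, $\mu^{-1}\Sigma\nabla f=2\dbar u\,\nabla f$ is bounded in $L^s$ by \eqref{uq}. By \eqref{second} and the boundedness of the Riesz transforms, $\nabla^2u$ is bounded in $L^s+L^2$. So $(\rho_j,u_j)$ satisfies all the bounds of Definition \ref{defstrong} uniformly in $j$.

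\smallskip
\textbf{3. Passage to the limit.} By the Aubin--Lions lemma \cite{Simon} and a diagonal argument, there is a subsequence such that, for all $T$ and all finite $q$,
\begin{gather*}
f_j\to\tilde f\ \text{ in }C([0,T];L^2_{\rm loc})\text{ and almost everywhere},\\
u_j\to\tilde u\ \text{ locally uniformly},\qquad \nabla u_j\rightharpoonup\nabla\tilde u\ \text{ in }L^q_{\rm loc}([0,\infty)\times\R^2).
\end{gather*}
Put $\tilde\rho=e^{2\tilde f}$. By \eqref{pow} and the Vitali theorem, $\rho_j^a\to\tilde\rho^a$ for every $a\in\R$ and $P_j(\rho_j)\to P(\tilde\rho)$, strongly in every $L^q_{\rm loc}$. Hence $(\tilde\rho,\tilde u)$ solves \eqref{cns}--\eqref{visc} in the sense of distributions and attains the initial data.

The limit inherits the bounds of Step 2. These bounds make every term of \eqref{cns} a locally integrable function, so the equations hold almost everywhere. Finally, for each $T<T^*$, Step 1 gives $(\rho_j,u_j)=(\rho,u)$ on $[0,T]$ for all large $j$. This proves (iii).
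\end{proof}

\appendix
\section{Some Basic Lemmas}\label{appA}

\begin{lem}[Trudinger \cite{Tru}]\label{trud}
There is an absolute constant $C$ such that, for all $q\in[2,\infty)$ and all squares $Q\subset\R^2$,
\[
\|g\|_q\le C\sqrt q\,\|g\|_{H^1},\qquad \big\langle|g-\langle g\rangle_Q|^q\big\rangle_Q^{1/q}\le C\sqrt q\,\|\nabla g\|_{L^2(Q)} .
\]
Consequently, $\langle\exp(k|g-\langle g\rangle_Q|)\rangle_Q\le C(k,\Lambda)$ whenever $k\ge0$ and $\|\nabla g\|_2\le\Lambda$.
\end{lem}

\begin{lem}[Coifman--Fefferman \cite{CF}, Muckenhoupt--Wheeden \cite{MW}]\label{muck}
Let $W$ be a positive measurable function on $\R^2$, and let $Q$ range over all squares.
\begin{enumerate}
\item[(i)] If $1<q<\infty$ and $\sup_Q\langle W^q\rangle_Q^{1/q}\langle W^{-q'}\rangle_Q^{1/q'}\le L$, then
\[
\|WR_iR_jg\|_q\le C(q,L)\|Wg\|_q .
\]
\item[(ii)] If $\sup_Q\langle W^4\rangle_Q\langle W^{-4}\rangle_Q\le L$, then
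\[
\|W(|x|^{-1}*g)\|_4\le C(L)\|Wg\|_{4/3} .
\]
\end{enumerate}
\end{lem}

The next lemma is the inequality of Brezis--Gallouet \cite{BG}, with the dependence on the exponent made explicit.

\begin{lem}\label{BG}
There is an absolute constant $C$ such that, for $\eps\in(0,1]$, integers $N\ge1$, and $g\in H^1\cap W^{1,2+\eps}$,
\[
\|g\|_\infty\le C\sqrt N\|g\|_{H^1}+C\eps^{-1}2^{-\eps N/3}\|\nabla g\|_{2+\eps}.
\]
\end{lem}

\begin{proof}
Use a Littlewood--Paley decomposition. By the Cauchy--Schwarz inequality on the Fourier side, the frequencies up to $2^N$ contribute at most $C\sqrt N\|g\|_{H^1}$. By the Bernstein inequality, the block at frequency $2^j$ is bounded by $C2^{-j\eps/(2+\eps)}\|\nabla g\|_{2+\eps}$. Summing over $j>N$ gives the second term.
\end{proof}

The last lemma is the classical local theory for hyperbolic--parabolic systems. It applies because \eqref{parab} is uniformly parabolic when $\rho$ is bounded above and below.

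\begin{lem}[\cite{Kaw,MN,VH}]\label{local}
Let $P\in C^\infty(0,\infty)$ with $P'>0$, and let \eqref{data} hold. Then \eqref{cns}--\eqref{ic} has a regular solution on an interval $[0,T_0]$. The time $T_0>0$ depends only on $(P,a_1,\bar\rho)$ and on upper bounds for $\|(\rho_0-\bar\rho,u_0)\|_{H^3}$ and $\|\rho_0^{-1}\|_\infty$. Two regular solutions with the same data coincide on their common interval of existence.
\end{lem}

\end{document}
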